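\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corol}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{defn}{\bf Definition}
\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{(\theenumi)}

\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Sym{{\mathbb S}}
\def\O{{\mathcal O}}
\def\F{{\mathcal F}}
\def\C{{\mathcal C}}
\def\B{{\mathrm B}}
\def\GF{{\langle\mathcal F\rangle}}
\def\Xn{{X\langle n\rangle}}
\def\Aut{\operatorname{Aut}}
\def\gr{\operatorname{gr}}
\def\fr#1{{\mathfrak #1}}

\begin{document}

\title[Compactification up to Frobenius]
{Normal crossing compactification up~to~Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A form of Hironaka's theorem that leaves the smooth locus unchanged is proved in all dimensions and characteristics. Every nonzero ideal sheaf on $\P^N$ becomes invertible on a projective modification that is an isomorphism off its zero set and is locally universally homeomorphic to a smooth variety with a simple normal crossing divisor. Every projective variety has a modification, isomorphic over any prescribed smooth open subset, that has this local form after multiplication by an affine space. In particular, this compactifies the spaces of unlabeled configurations in every characteristic.

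In characteristic~0 the argument derives resolution of singularities, with control of the smooth locus, from the moduli of stable curves.
\end{abstract}

\maketitle

\section*{Introduction}

Fulton and MacPherson compactified the space of $n$ distinct labeled points in a smooth variety $X$ by a normal crossing divisor~\cite{FM}. Ulyanov's polydiagonal compactification $\Xn$ refines theirs so that in characteristic~0 the isotropy subgroups of $\Sym_n$ become abelian~\cite{Ul}. The aim was to desingularize $X^n\!/\Sym_n$ by toric methods, and so to compactify the space $\B(X,n)$ of unlabeled configurations. In characteristic~$p$ this plan breaks down already for $n=p$. The screen that shows the points of $\mathbb F_p$ on a line is fixed by translations, and toric methods say nothing about the quotient.

The same obstacle stands in the way of resolution in general. De Jong showed that every variety is, up to a modification and a purely inseparable cover, a finite quotient of a smooth one~\cite{dJ1,dJ2}. In characteristic~0, Abramovich and de Jong resolved such quotients torically~\cite{AdJ}, and Bogomolov and Pantev found a related proof~\cite{BP}. These arguments meet a second obstacle, present in every characteristic: they blow up smooth points, so they do not compactify a given smooth variety.

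In characteristic~$p$, resolution is known in dimension at most three~\cite{CP}. In higher dimensions there are Gabber's alterations of degree prime to a given $\ell\ne p$ \cite{ILO} and Temkin's purely inseparable uniformization of a single valuation~\cite{Tem}; neither preserves the smooth locus. Recent work on large characteristic is reported in~\cite{PS}. General resolution has been announced in~\cite{Hu,Tian}, but nothing below depends on those announcements.

The present paper overcomes both obstacles at the cost of local purely inseparable covers. A \emph{radicial cover} is a finite surjection of normal varieties with purely inseparable extension of function fields. It is a universal homeomorphism, and a power of Frobenius factors through it. Say that a normal variety $Y$ with a closed subset $D$ has \emph{normal crossings up to Frobenius} if each point has a Zariski neighborhood with a smooth radicial cover in which the reduced preimage of $D$ is a simple normal crossing divisor. The perfection of $Y$ is then perfectly smooth in the sense of~\cite{Zhu}.

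Let $X\subseteq\P^N$ be a projective variety of codimension~$c$, and let $Z\ne X$ be a closed subset containing its singular points. I construct a projective birational morphism $X'\to X$, with $D$ the preimage of $Z$, that has the following properties.
\begin{list}{$\triangleright$}{}
\item It is an isomorphism over $X\smallsetminus Z$.
\item If $X=\P^N$, then $(X',D)$ has normal crossings up to Frobenius, and any given ideal with zero set $Z$ can be made invertible (Theorem~\ref{main}).
\item For every $X$, the pair $(X'\times\A^c,D\times\A^c)$ has normal crossings up to Frobenius (Theorem~\ref{general}).
\end{list}
Thus every smooth quasiprojective variety, $\B(X,n)$ among them, has a compactification whose local \'etale cohomology, with coefficients prime to~$p$, is that of a normal crossing compactification. In characteristic~0 there are no radicial covers and the factor $\A^c$ cancels, so one recovers Hironaka's theorem~\cite{Hir}.

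These results stop short of resolution in characteristic~$p$. The local covers are not shown to glue, so the question of Abramovich and Oort on smooth purely inseparable alterations~\cite{AO} is not answered either. I do not know whether the factor $\A^c$ can always be removed.

Several ideas are borrowed. The towers of stable curves are de Jong's. Blowups of products of given forms are the tropical compactifications of Tevelev, and Proposition~\ref{tropical} is an analogue of the existence of sch\"on open subsets in characteristic~0~\cite{Tev,LQ}. Closing a family of polynomials under derivatives comes from Thom's lemma in real algebraic geometry~\cite{BCR}. Weakening the ramification of a family of curves by roots on its base is central to Temkin's work. Lemma~\ref{cyclic} is a toroidal version of a criterion of Kir\'aly and L\"utkebohmert~\cite{KL}, phrased with the logarithmic fixed ideal of Kato and Saito~\cite{KS}. Ideals made invariant under small coordinate changes by adding derivatives appear in W{\l}odarczyk's homogenization~\cite{Wl}.

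\subsection*{Standing assumptions}
The field $\Bbbk$ is algebraically closed, and varieties are irreducible. In characteristic~0 put $p=1$; all $p$-groups are then trivial. Points are closed unless stated otherwise.

\subsection*{Outline of the paper}
Section~\ref{sec-examples} illustrates the two main devices, and Section~\ref{sec-toroidal} collects toroidal facts. In Section~\ref{sec-tower}, a set of forms is enlarged to one that is closed under derivatives and whose complement is covered by a tower of curves. Section~\ref{sec-isotropy} treats the quotient of this tower by its Galois group. Section~\ref{sec-construct} removes the superfluous part of the boundary and proves Theorem~\ref{main}. The last section passes to subvarieties and to configuration spaces.

\section{Two small examples}
\label{sec-examples}

This section is informal and is not used in the proofs.

Let a finite group of translations $(x,y)\mapsto(x+a,y+b)$ act near the point $s=t=0$ of $\P^1\times\P^1$, where $s=1/x$ and $t=1/y$. A translation multiplies $s$ and $t$ by approximately $1-as$ and $1-bt$. Where one of these displacements is much larger than the other, the group essentially moves only one coordinate, and the quotient behaves like that of a curve. The difficult region is where $s$ and $t$ have comparable orders of vanishing. Replacing $s$ by $s^{1/q}$, for a large power $q$ of~$p$, is an equivariant homeomorphism that moves this region elsewhere. Each point is easy for some~$q$, and this is why the radicial covers are only local.

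Now let $Z$ be the cusp $f=y^2-x^3=0$, which for $p\ne2,3$ is the discriminant of three points on a line. Closing $\{f\}$ under derivatives adds the axes $x=0$ and $y=0$ to the boundary. In general such added hypersurfaces are singular away from $Z$, where nothing may be blown up. So put $e=f^2$ and replace $x$ by the ideal $(x,e)$, which is trivial off $Z$. Where $x$ generates this ideal nothing has changed. Every other point is carried to such a place by a small translation $x\mapsto x+ve$, with $v\in\Bbbk$ general, and the translation preserves the ideal. Hence no new singularities appear.

\section{Toroidal background}
\label{sec-toroidal}

A \emph{pair} is a normal variety with a proper closed subset, its \emph{boundary}; the complement is its \emph{interior}. It is \emph{strict} if no component of the boundary has two analytic branches at a point. It is \emph{toroidal} if it is \'etale locally, or equivalently formally, a toric variety with its toric boundary. The torus orbits then define its \emph{strata}, which are taken connected. A pair is \emph{toroidal up to Frobenius} if it has toroidal radicial covers Zariski locally. The facts in the next two paragraphs are standard~\cite{Kato,KKMS}.

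Let $A$ be the complete local ring of a toroidal pair at a point~$u$. A \emph{monomial} is a nonzero element of $A$ whose divisor lies in the boundary. Units are monomials, and so are all divisors of monomials. The monomials form a monoid $M$, and $\Lambda_u=M^{\rm gp}/A^\times$ is a lattice. For a strict pair its elements are represented by rational functions. Ideals of closed unions of strata are generated by monomials, and divisorial fractional ideals supported on the boundary by elements of $M^{\rm gp}$. Any set of monomials generating an ideal contains, up to units, its minimal monomial generators.

A \emph{toroidal blowup} is the normalized blowup of a fractional ideal locally generated by elements of $M^{\rm gp}$. It is again toroidal. Its lattices are quotients of the old ones, its strata are torsors under tori over the old strata, and its logarithmic differentials are pulled back from below.

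Call $t_1,\dots,t_N\in M^{\rm gp}$ \emph{coordinates} if the $d\log t_i$ form a basis of the logarithmic differentials. Then $\Z^N\to\Lambda_u$ has finite cokernel of order prime to~$p$. By extracting roots of units, extend $\lambda\mapsto t^\lambda$ to a lattice $\Lambda$ that contains $\Z^N$ with index prime to $p$ and maps onto $\Lambda_u$. Comparison of cotangent spaces shows that
\begin{equation}
\label{chart}
A\text{ is the completion of }\Bbbk[Q]\text{ at a point},\qquad
Q=\{\lambda\in\Lambda\mid t^\lambda\in A\}.
\end{equation}

Toric resolution carries over to the present setting.

\begin{lem}
\label{subdivide}
Let $(W,D)$ be strict and toroidal up to Frobenius. A finite sequence of normalized blowups turns it into a pair with normal crossings up to Frobenius. Locally, each center is trivial or is a sum of ideals $\O(-n_iD_i)$, where the $D_i$ are components of the current boundary.
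\end{lem}

\begin{proof}
Let $W'$ be a local toroidal cover with $\O_{W'}^q\subset\O_W$, and let $D_i'$ be the pullback of $D_i$. Then
$$
\O(-nD_i')^{[q]}\subset\O(-qnD_i)\,\O_{W'}\subset\O(-qnD_i'),
$$
and for sufficiently divisible $n$ the outer ideals have the same integral closure. So the blowups in question, with sufficiently divisible $n_i$, are covered by toroidal blowups of $W'$. Blowing up each $\O(-nD_i)$ in turn makes all cones simplicial and adds no divisors.

At a point $w$ lying on exactly $D_1,\dots,D_r$, the Cartier divisors form a subgroup of finite index in $\bigoplus\Z D_i$. Let $m(w)$ be the prime-to-$p$ part of this index. Cartier divisors on $W$ and $W'$ agree after inverting $p$, so $m(w)$ is the prime-to-$p$ part of the multiplicity of the cone of $W'$.

Suppose that the maximum of $m$ exceeds~1 and is attained at~$w$. There are $a_i\in[0,1)\cap m(w)^{-1}\Z$, not all zero, such that $\sum a_in_i\in\Z$ whenever $\sum n_iD_i$ is Cartier at~$w$. Blow up $\sum_{a_i\ne0}\O(-(n/a_i)D_i)$ along the connected component of its support through~$w$. This is the star subdivision at the vector $(a_i)$. It replaces each affected cone, with value $m'$ say, by cones whose values divide the positive integers $a_im'<m'$. The number of strata with maximal $m$ drops, and strictness persists. Eventually $m=1$ everywhere.

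Now $W'$ is locally smooth over a simplicial affine toric variety whose multiplicity is a power of~$p$. An affine space is a radicial cover of the latter; pull it back.
\end{proof}

\section{Closed families and towers of curves}
\label{sec-tower}

The Hasse derivatives of a polynomial are defined by $f(x+v)=\sum v^\alpha\partial_\alpha f(x)$.

\begin{defn}
A \emph{closed family} is a finite set $\F$ of nonzero forms in $x_0,\dots,x_N$ that contains the variables and all nonzero Hasse derivatives of its members. The open subset of $\P^N$ where no member vanishes is denoted by $\P_\F$.
\end{defn}

Every finite set of nonzero forms lies in a closed family. When a form $f$ is used as a function, it means $f/x_0^{\deg f}$. The members of $\F$ thus generate a subgroup $\GF$ of $K^\times$, where $K=\Bbbk(\P^N)$.

\begin{prop}
\label{tower}
Given finitely many nonzero forms and a finite extension of $K$, there exist a closed family $\F$ containing the forms, a finite normal extension $L/K$ containing the given one, with group $G=\Aut(L/K)$, and a tower
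$$
U=U_N\to U_{N-1}\to\dots\to U_0
$$
of $G$-equivariant log smooth morphisms of strict projective toroidal pairs, with $\dim U_i=i$ and $\Bbbk(U)=L$, such that:
\begin{enumerate}
\item the interior of $U$ is the normalization of $\P_\F$ in $L$;
\item the group $\GF$ spans $\Lambda_u\otimes\Q$ at every point $u\in U$;
\item no stratum of $U$ contains a complete curve;
\item for each $\sigma\in G$ and each $i$, the fixed set of $\sigma$ in $U_i$ is a union of strata, and $\sigma$ acts trivially on the lattices of its fixed points.
\end{enumerate}
\end{prop}

\begin{rem}
By (b), distinct boundary branches at a point induce nonproportional order functions on $\GF$. So (b) implies the strictness of $U$ and the second half of (d) for $i=N$. All the properties survive an equivariant toroidal blowup of~$U$. For (d), note that over a fixed stratum $\sigma$ acts on each new stratum by a torus translation of finite order. This translation is constant, so it has no fixed points unless it is trivial.
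\end{rem}

\begin{proof}
Use induction on $N$, the case $N=0$ being trivial. Write $K=K'(x)$, where $K'=\Bbbk(\P^{N-1})$ and $x=x_N/x_0$, and regard forms as polynomials in $x$ over~$K'$. I use the properness of the moduli of stable pointed curves in the following form \cite[\S2.24]{dJ1}: a smooth stable pointed curve over a function field extends to a stable curve over a projective model of some finite extension. Over a normal base, isomorphisms of generic fibers of stable curves extend.

Say that $\F$ \emph{controls} a nonzero element $g$ algebraic over $K$ if the nonzero coefficients of its minimal polynomial lie in $\GF$. Given (a), a controlled $g\in L$ is a unit on the interior. Its class in $\Lambda_u$ lies in the rational span of $\GF$. Indeed, every monomial valuation at $u$ takes the same value on two terms of the minimal equation. Finitely many hyperplanes cannot cover the cone of these valuations, so two terms have the same class.

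\smallskip
\emph{Construction.}
Assume the given extension $L_0$ normal. Let $C$ be the smooth projective curve over $\overline{K'}$ with function field $L_0\overline{K'}$. Choose a finite set $\Sigma_0\subset C$ of at least three points, containing the poles of $x$ and all fixed points of nontrivial automorphisms of $C$ over the $x$-line. Extend $(C,\Sigma_0)$ to a stable curve $\C_0\to B_0$, where $B_0$ is projective and $\Bbbk(B_0)$ is a finite extension of $K'$ so large that $\Bbbk(\C_0)=L_0\Bbbk(B_0)$.

Choose finitely many nonzero rational functions on $\C_0$ that include local generators, near every point, for the ideals of the marked sections and of the subscheme of nodes. At a node $zw=a$ the latter ideal is $(z,w)$. Let $\F_1$ be a closed family that contains the given forms and controls these functions, and such that each finite value of $x$ on $\Sigma_0$ is a root of a member. Let $\Sigma\supset\Sigma_0$ be the set of all points of $C$ where $x$ is infinite or is a root of a member of $\F_1$. Extend $(C,\Sigma)$ to a stable curve $\C_1\to B_1$, with $B_1$ projective and generically finite over~$B_0$.

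There is a dense open set $O\subset B_1$ over which $\C_1$ is smooth, the members of $\F_1$ have regular roots and invertible leading coefficients, and $x$ defines a finite map to $O\times\P^1$ under which the marked sections form the preimage of the roots and~$\infty$. Apply the inductive hypothesis to $\Bbbk(B_1)$, obtaining $\F'$, $L'$ and a tower with top~$U'$. Require $\F'$ to control the ratios of homogeneous coordinates of $B_1$ and an equation of a hypersurface containing $B_1\smallsetminus O$. After an equivariant toroidal blowup, $U'\to B_1$ is then a morphism that sends the interior into~$O$.

Put $\F=\F_1\cup\F'$, $L=L_0L'$ and $U=\C_1\times_{B_1}U'$. Its boundary consists of the marked sections and the preimage of the boundary of $U'$. Each node has an equation $zw=a$ with $a$ a monomial of $U'$, so $U$ is toroidal and log smooth over~$U'$. The group $G$ preserves $L'$ and $\Sigma$, hence acts on~$U$. Property (a) holds by the choice of~$O$.

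Call the nodes and marked points of the fibers \emph{special}. A stratum of $U$ either consists of special points and is finite \'etale over a stratum of $U'$, or consists of nonspecial points and is a family of affine curves over one. This proves~(c).

\smallskip
\emph{Proof of} (b).
Let $u$ lie over $b\in U'$. If $u$ is nonspecial, then $\Lambda_u=\Lambda_b$. Otherwise $\Lambda_u/\Lambda_b\simeq\Z$, and the class of a function $g$ in this group is computed as follows. Take a component $E$ of the fiber through $u$, divide $g$ by a Laurent monomial at $b$ to make it a unit generically along $E$, and restrict. The resulting function $\bar g$ on $E$ is defined up to a constant, and its order at $u$ is the class, or \emph{slope}, of~$g$. The slopes on the two branches of a node are opposite, and those on a component add up to zero. It suffices to find a controlled function with nonzero slope at~$u$.

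Forgetting $\Sigma\smallsetminus\Sigma_0$ gives a map $U\to\C_0\times_{B_0}U'$ that contracts trees of rational curves~\cite{Knudsen}. There are two cases.

In the first, $u$ is a marked point from $\Sigma\smallsetminus\Sigma_0$, or a node that cuts off a tree all of whose marked points are from $\Sigma\smallsetminus\Sigma_0$. Some $f\in\F_1$ vanishes at one of these marked points, and it has a pole at none of them. Up to sign its slope at $u$ is the number of those zeros, which is positive.

In the second, $u$ lies on the chain that joins the two sides of a node of $\C_0$, or that joins a component of $\C_0$ to one of its marked points. The local parameters $z,w$, respectively $z$, at that special point of $\C_0$ are monomials at~$u$. Their slopes are constant along the chain, hence equal to $\pm1$. They generate the same ideal as some controlled functions, which are monomials too. So one of the latter equals $z$ or $w$ up to a unit.

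\smallskip
\emph{Proof of} (d).
Let $\sigma$ fix $u$. By induction it fixes the stratum of $b$ pointwise. If $u$ is special, its stratum is a connected \'etale cover of that of $b$, so it is fixed as well. Let $u$ be a nonspecial point of a component $E$ of the fiber. Automorphism schemes of stable curves are finite and unramified, so it is enough to show that $\sigma$ is trivial on~$E$.

By (b), some $f\in\F$ has nonconstant $\bar f$ on $E$. Hence for one of its roots $\xi\in L'$ and a Laurent monomial $m$ at $b$, the function $\zeta=(x-\xi)/m$ is a unit at $u$ with nonconstant restriction $\bar\zeta$. We have $\sigma\zeta=\alpha\zeta+\beta$, where $\alpha=m/\sigma m$ is a unit at $b$, and $\beta\in L'$ is regular at $u$ and so at~$b$.

Choose a valuation ring of $L'$ centered at $b$ with residue field $\Bbbk$, and pull $U$ back to it. The generic point of $E$ defines a valuation $\omega$ of $L$ with residue field $\Bbbk(E)$. Since $\bar\zeta$ is transcendental, $\omega$ restricts to the Gauss valuation of $L'(\zeta)$. So every $\bar f$, $f\in\F$, is a polynomial in $\bar\zeta$. As $\F$ is closed, its nonzero Hasse derivatives are again of this form.

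Take $\bar f$ of the least positive degree~$n$. Then $\binom nj=0$ in $\Bbbk$ for $0<j<n$, so $n$ is a power of~$p$. Since $f$ is invariant, $\sigma$ multiplies $\bar f$ by a constant. The constant is~1, because $\bar f$ has no zero or pole at the fixed point~$u$. Comparing leading coefficients gives $\alpha(b)^n=1$, so $\alpha(b)=1$. Evaluation at $u$ then gives $\beta(b)=0$. Thus $\sigma$ fixes $\bar\zeta$.

In a normal extension the decomposition group of a valuation maps onto the automorphism group of the residue extension \cite[V, \S2]{Bou}. So $\sigma$ agrees on $E$ with some $\tau\in\Aut(L/L'(x))$. Near $u$, the fixed scheme of $\tau$ on the smooth curve $U\to U'$ is given by one equation. If $\tau$ were nontrivial on $E$, a component of this scheme through $u$ would be quasifinite over $U'$ at $u$, hence would dominate $U'$. It would be a marked section by the choice of $\Sigma_0$, whereas $u$ is nonspecial.
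\end{proof}

\section{Isotropy and quotients}
\label{sec-isotropy}

Let $A$ be a complete toroidal ring with coordinates $t_1,\dots,t_N$. Let $\sigma$ be an automorphism of $p$-power order that multiplies each monomial by a unit. Put
$$
\delta_i(\sigma)=\sigma t_i/t_i-1,\qquad
J(\sigma)=\bigl(\delta_1(\sigma),\dots,\delta_N(\sigma)\bigr).
$$
These are nonunits, since $\Bbbk^\times$ has no $p$-torsion. By (\ref{chart}), the ideal $J(\sigma)$ contains all $\sigma a-a$ for $a\in A$ and all $\sigma m/m-1$ for $m\in M^{\rm gp}$. In particular, it does not depend on the coordinates.

\begin{defn}
The automorphism $\sigma$ is \emph{$h$-dominated} by $t_i$ if $\delta_i(\sigma)$ is a monomial whose $h$-th power divides $\delta_j(\sigma)$ for all $j\ne i$.
\end{defn}

\begin{lem}
\label{cyclic}
Let $\sigma$ have order $p>1$ and be $h$-dominated by $t_1$, where $h\geqslant p$. Put $\delta=\delta_1(\sigma)$ and $\theta=\prod_{k=1}^{p-1}(1-\sigma^kt_1/t_1)^{-1}$. Then $A^\sigma$ is toroidal, with coordinates
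$$
t_1'=\prod_{k=0}^{p-1}\sigma^kt_1,\qquad
t_j'=\sum_{k=0}^{p-1}\sigma^k(\theta t_j)\quad(j>1),
$$
and $t_j'/t_j\equiv1\bmod\delta^{h-p+1}$ for $j>1$.
\end{lem}

\begin{proof}
We have $\delta_1(\sigma^k)\equiv k\delta\bmod\delta^2$, so $\theta\in\delta^{1-p}A$. The trace of $\theta$ is~1 by Lagrange interpolation. Therefore
$$
t_j'/t_j-1=\sum_k\sigma^k(\theta)\,\delta_j(\sigma^k)\in\delta^{h-p+1}A.
$$
Hence $t_1,t_2',\dots,t_N'$ are coordinates, and we may assume $t_2,\dots,t_N$ invariant. In the notation of (\ref{chart}), $\sigma t^\lambda=(1+\delta)^{\lambda_1}t^\lambda$.

Let $Q'\subset Q$ be defined by $\lambda_1\equiv0\bmod p$, and let $B$ be the corresponding completion of $\Bbbk[Q']$. Since $t_1'/t_1^p\equiv1\bmod\delta$, the rule
$$
\lambda\longmapsto t^\lambda\,(t_1'/t_1^p)^{\lambda_1/p}
$$
defines a homomorphism $B\to A^\sigma$.

Filter all three rings by a monomial valuation with integer values that is positive on nonunit monomials. The operator $(\sigma-1)/\delta$ preserves monomial ideals, and on $\gr A$ it induces the derivation $t^\lambda\mapsto\lambda_1t^\lambda$. The kernel of this derivation is $\gr B$, and it contains $\gr A^\sigma$. So $B\to A^\sigma$ is bijective on graded rings, and by completeness it is an isomorphism.
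\end{proof}

\begin{lem}
\label{pgroup}
Let $A_1\to A_2\to\cdots$ be local homomorphisms of complete toroidal rings that take monomials to monomials and fixed coordinates $t_i$ to coordinates. Suppose that of any two monomials, one divides the other in some later ring. Let a $p$-group $P$ act compatibly and faithfully on these rings, multiplying monomials by units. If every $\sigma\ne1$ is $|P|^2$-dominated by some coordinate, then $A_l^P$ is toroidal for large~$l$.
\end{lem}

\begin{proof}
Use induction on $|P|$, and put $h=|P|^2$. Write $J(\rho)=(m_\rho)$ for $\rho\ne1$. After dropping some terms of the sequence, these ideals are totally ordered. The elements $\rho$ with the smallest $J(\rho)$, together with~1, form a normal subgroup. It contains a central element $\sigma$ of order $p$, dominated by $t_1$ say. By Lemma~\ref{cyclic} the rings $A_l^\sigma$ form a sequence of the same kind.

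It remains to check that each $\rho\notin\langle\sigma\rangle$ is $(h/p^2)$-dominated in the coordinates $t_j'$; here $h\geqslant p^4$. Write $A=A_l$, let $\rho$ be dominated by $t_i$, and put
$$
m=m_\rho,\qquad h'=h-p+1>h/p,\qquad\delta_j'=\rho t_j'/t_j'-1.
$$
Since $m$ divides $m_\sigma$,
$$
\delta_1'=\prod_k\sigma^k\bigl(1+\delta_1(\rho)\bigr)-1,\qquad
\delta_j'\equiv\delta_j(\rho)\bmod m^{h'}\quad(j>1).
$$
Thus $m^{h'}$ divides $\delta_j'$ for all $j\ne i$, and it suffices to show that $\delta_i'$ divides~$m^p$. For $i\ne1$ this is clear.

Let $i=1$, and let $J'\subset A^\sigma$ be the ideal of all the $\delta_j'$. Consider
$$
\Phi(T)=\prod_k(T-\sigma^kt_1)=\sum_re_rT^{p-r}.
$$
The coefficient $e_r$ lies in $(t_1^rA)^\sigma$, a divisorial fractional ideal generated by Laurent monomials of $A^\sigma$. Hence $\rho e_r-e_r\in J't_1^rA$. Evaluating $\Phi-\rho\Phi$ at $\rho t_1$ gives
$$
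\prod_k\sigma^k\bigl(\delta_1(\sigma^{-k}\rho)\bigr)
=\prod_k\bigl(\rho t_1/\sigma^kt_1-1\bigr)\in J'A.
$$
The minimality of $J(\sigma)$ implies $J(\sigma^{-k}\rho)=(m)$. For $j>1$ the element $\delta_j(\sigma^{-k}\rho)$ is divisible by $m^h$, so $\delta_1(\sigma^{-k}\rho)$ generates $(m)$. Therefore $m^p\in J'A\subset(\delta_1',m^{h'})$. As $h'>p$ and $m$ is a nonunit, $\delta_1'$ divides~$m^p$.
\end{proof}

Return to the tower of Proposition~\ref{tower}. Enumerate the group $\GF$, and let $U^{(l)}$ be the normalized closure of the graph of the rational map $U\dashrightarrow(\P^1)^l$ given by its first $l$ elements. This is an equivariant toroidal blowup.

\begin{prop}
\label{quotient}
For large $l$, the quotient by $G$ of every equivariant toroidal blowup of $U^{(l)}$ is toroidal up to Frobenius.
\end{prop}

\begin{proof}
For a power $q$ of $p$, put $q_i=q^{N-i}$, and let $L^{[q]}$ be the compositum of the fields $\Bbbk(U_i)^{1/q_i}$. The group $G$ acts on it. For an equivariant toroidal blowup $V$ of $U$, let $V^{[q]}$ be its normalization in $L^{[q]}$. By log smoothness there are, at any point, coordinates such that $t_1,\dots,t_i$ are coordinates on $U_i$ for each~$i$. Then $L^{[q]}$ is generated over $L$ by the $t_i^{1/q_i}$. By (\ref{chart}), the pair $V^{[q]}$ is toroidal with these roots as coordinates.

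Call a point of $V$ \emph{good} if, for some $q$, the pair $V^{[q]}/G$ is toroidal at the corresponding point. This is an open condition. It passes to all points above in an equivariant toroidal blowup: the norms of monomials under the stabilizer are their powers up to units, so the quotient of the blowup is locally the blowup of an ideal of norms. It is therefore enough to show that all points of some $U^{(l)}$ are good.

Suppose not. The images in $U^{(l)}$ of the later bad sets are closed and decrease, so they stabilize. Hence there is a compatible sequence of bad points $u_l$. By (b), any two monomials become comparable along this sequence. The stabilizers of the $u_l$ are eventually one group~$H$.

The rule $\sigma\mapsto\bigl(m\mapsto(\sigma m/m)(u_l)\bigr)$ maps $H$ to $\operatorname{Hom}(\Lambda_{u_l},\Bbbk^\times)$. By (d), its kernel $P$ acts unipotently on the cotangent space, so $P$ is a $p$-group. The order of $H/P$ is prime to~$p$.

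Fix $\sigma\ne1$ in $P$ and write $\delta_j=\delta_j(\sigma)$. The ideal $J_i=(\delta_1,\dots,\delta_i)$ defines the fixed set of $\sigma$ in $U_i$, so by (d) its radical there is generated by monomials. For large $l$ this radical generates a principal ideal $(\mu_i)$ at $u_l$, where $\mu_i$ is zero or a monomial, and
$$
\mu_i^n\in J_i\subset(\mu_i)
$$
for some~$n$. Here $\mu_0=0$, while $\mu=\mu_N$ is a nonunit monomial.

Let $i$ be the least index such that $\mu_i$ eventually divides a power of~$\mu$. Then $\mu^a\in J_i\subset(\mu_{i-1},\delta_i)$ for some $a$, and every given power of $\mu$ eventually divides $\mu_{i-1}$. Consequently:
\begin{list}{$\diamond$}{}
\item $\delta_i$ eventually divides $\mu^a$, so it is a monomial;
\item $\mu$ divides $\delta_j$ for $j>i$;
\item every given power of $\delta_i$ eventually divides $\delta_j$ for $j<i$.
\end{list}
On $(U^{(l)})^{[q]}$ the element $\delta_j$ is replaced by $\delta_j^{1/q_j}$. Choose $q\geqslant a|P|^2$ for all $\sigma$, and then take $l$ large. Every $\sigma\ne1$ in $P$ becomes $|P|^2$-dominated. By Lemma~\ref{pgroup}, the ring $B$ of $P$-invariants of the complete local ring is toroidal for large~$l$. If $P$ is trivial, take $q=1$.

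Write $B=\Bbbk[[Q_0]][[y_1,\dots,y_s]]$ with a sharp monoid $Q_0$. The group $H/P$ multiplies monomials by units and, by (d), fixes the closed stratum pointwise. Averaging makes the $y_j$ invariant and the elements of a basis of $Q_0^{\rm gp}$ semi-invariant. The ring $B^{H/P}$ is then toroidal. So $u_l$ is good, a contradiction.
\end{proof}

An \emph{$\F$-ideal} is a nonzero ideal sheaf on $\P^N$ generated by products of members of~$\F$.

\begin{prop}
\label{tropical}
Every finite set of nonzero forms lies in a closed family $\F$ that has an $\F$-ideal $\fr m$ with the following property. For every $\F$-ideal $\fr b$, the normalized blowup $Y$ of $\fr m\fr b$, with interior $\P_\F$, is toroidal up to Frobenius. Distinct boundary branches at a point of $Y$ induce nonproportional order functions on $\GF$.
\end{prop}

\begin{proof}
Take $\F$, $U$ and $l$ as above. For each pair of distinct strata of $U$ with $S_2\subset\overline{S_1}$, property (b) gives an element of $\GF$ that is a unit along $S_1$ and is regular and zero along $S_2$. Choose $\fr m$ so that these elements, and the first $l$ elements of $\GF$, become morphisms to $\P^1$ on its blowup.

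The normalized closure $V$ of the graph of $U\dashrightarrow Y$ is an equivariant toroidal blowup of $U^{(l)}$. A complete curve in $V$ contracted in $Y$ would map onto a curve in~$U$. By (c), that curve would pass from a stratum $S_1$ to a smaller stratum $S_2$. The chosen element would be nonconstant on it, although it factors through~$Y$.

So $V\to Y$ is finite and $V/G\to Y$ is a radicial cover. It respects the boundaries by~(a). Now apply Proposition~\ref{quotient} and the remark after Proposition~\ref{tower}.
\end{proof}

\section{Construction of the resolution}
\label{sec-construct}

The blowups of Proposition~\ref{tropical} change $\P^N$ along all the hypersurfaces of~$\F$. They will now be cut back to the given subscheme.

\begin{thm}
\label{main}
Let $\fr z$ be a nonzero ideal sheaf on $\P^N$ with zero set~$Z$. There is a projective birational morphism $W\to\P^N$, with $D$ the preimage of $Z$, such that:
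\begin{enumerate}
\item it is an isomorphism over $\P^N\smallsetminus Z$;
\item the ideal $\fr z\O_W$ is invertible;
\item the pair $(W,D)$ has normal crossings up to Frobenius.
\end{enumerate}
\end{thm}

Fix a power $\fr e=\fr z^\ell$ with $\ell\geqslant2$. Call an ideal sheaf $\fr a$ \emph{stable} if $\fr e^{|\beta|}\partial_\beta\fr a\subset\fr a$ for all $\beta$ in each standard affine chart. The ideal $\fr e$ is stable, and so are sums and products of stable ideals. For a nonzero form $f$, put
$$
f^\sharp=\sum_\alpha\fr e^{|\alpha|}\cdot(\partial_\alpha f).
$$
By homogeneity, in each chart the derivatives in the affine coordinates suffice to generate it. The Leibniz rule shows that $f^\sharp$ is stable. It contains a power of $\fr e$, because some derivative of $f$ is a nonzero constant.

For a chart $\A^N$ and a polynomial $e\in\fr e$, consider the family of \emph{small translations}
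$$
T\colon\A^N\times\A^N\to\A^N\times\A^N,\qquad
T(x,v)=(T_vx,v)=\bigl(x+e(x)v,\,v\bigr).
$$

\begin{lem}
\label{lift}
Near $Z\times\A^N$ the map $T$ is \'etale and preserves every stable ideal. It therefore lifts to an \'etale map near $D\times\A^N$ in $W\times\A^N$, for any normalized blowup $W$ of a stable ideal, with $D$ the preimage of~$Z$.
\end{lem}

\begin{proof}
As $e\in\fr z^2$, the map $T$ fixes each point of $Z\times\A^N$ and induces an automorphism of its complete local ring. Taylor's formula gives $T^*\fr a\subset\fr a$ for stable~$\fr a$. An automorphism of a Noetherian ring that maps an ideal into itself maps it onto itself. Finally, normalized blowups commute with \'etale base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{tropical} to a set of forms that includes generators of~$\fr z$. Since $\F$ is closed, $f^\sharp$ is an $\F$-ideal for every $f\in\F$. Choose products of members of $\F$ that generate $\fr m$, and let $\fr m^\sharp$ be the ideal obtained by replacing each factor $f$ with $f^\sharp$. Let $W$ be the normalized blowup of the stable $\F$-ideal
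\begin{equation}
\label{center}
\fr b=\fr e\cdot\fr m^\sharp\cdot\prod_{f\in\F}f^\sharp.
\end{equation}
Its zero set is $Z$, and all its factors become invertible on~$W$. This gives (a) and~(b).

Let $R\subset W$ be the open set where each $f\in\F$ generates $f^\sharp\O_W$. On $R$ the ideal $\fr m$ equals $\fr m^\sharp$, so it is invertible. Hence $R$ is also an open subset of the normalized blowup of $\fr m\fr b$. On $R$ the members of $\F$ vanish only along $D$, so the two boundaries agree. By Proposition~\ref{tropical}, the pair $(W,D)$ is toroidal up to Frobenius along~$R$.

Let $w\in D$ be arbitrary. Choose a chart and a polynomial $e\in\fr e$ that generates $\fr e\O_{W,w}$. If $s$ generates $f^\sharp\O_{W,w}$, then
$$
\frac{T_v^*f}{s}(w)=\sum_\beta v^\beta\,\frac{e^{|\beta|}\partial_\beta f}{s}(w)
$$
is a nonzero polynomial in~$v$. So for general $v$, the function $T_v^*f$ generates $f^\sharp=T_v^*f^\sharp$ at $w$, for all $f\in\F$ at once. This says that $T_v(w)\in R$. By Lemma~\ref{lift}, the map $T_v$ is \'etale at $w$ and preserves~$D$. Pulling back a toroidal cover shows that $(W,D)$ is toroidal up to Frobenius at~$w$.

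Distinct branches of $D$ at $T_v(w)$ are distinguished by the orders of the members of $\F$, that is, by the orders of the ideals $f^\sharp$. These ideals are preserved by $T_v$, so the same holds at~$w$. Thus $(W,D)$ is strict, and Lemma~\ref{subdivide} completes the proof.
\end{proof}

The next section needs two more features of this construction.

\begin{corol}
\label{supplement}
Given $\ell\geqslant2$ and nonzero forms $\gamma_1,\dots,\gamma_r$, one can choose $W$ in Theorem~\ref{main} so that $\sum\gamma_j^\sharp$ is invertible on it, and each family $T$ lifts near $D\times\{0\}$ to an \'etale map preserving the boundary.
\end{corol}

\begin{proof}
Put the $\gamma_j$ into $\F$ and multiply (\ref{center}) by $\sum\gamma_j^\sharp$; the proof is unchanged. A lift of $T$ is the identity for $v=0$, so near $D\times\{0\}$ it preserves each boundary component. It therefore preserves the centers in Lemma~\ref{subdivide} and lifts through each of those blowups.
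\end{proof}

\section{Arbitrary varieties and configuration spaces}
\label{sec-general}

Small translations in directions normal to a subvariety sweep out a neighborhood of its proper transform. This transfers the result from the ambient space.

\begin{thm}
\label{general}
Let $X\subseteq\P^N$ be a projective variety of codimension $c$, and let $Z\ne X$ be a closed subset such that $X\smallsetminus Z$ is smooth. There is a projective birational morphism $X'\to X$, with $D'$ the preimage of $Z$, such that:
\begin{enumerate}
\item it is an isomorphism over $X\smallsetminus Z$;
\item the pair $(X'\times\A^c,D'\times\A^c)$ has normal crossings up to Frobenius.
\end{enumerate}
\end{thm}

\begin{proof}
Assume $c>0$. Let $\fr z$ be the ideal of $Z$ in $\P^N$, and let $\fr j\subset\O_X$ be the Jacobian ideal, generated by the $c\times c$ minors of the Jacobian matrices of equations of~$X$. Its zero set lies in $Z$, so we can choose $\fr e=\fr z^\ell$, $\ell\geqslant2$, with
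$$
\fr e\O_X\subset\fr z\fr j.
$$
Let $\fr g$ be the ideal sheaf of those functions that vanish on $X$ and whose first derivatives restrict to elements of~$\fr j$. Choose forms $\gamma_j$ generating it, and put $\fr g^\sharp=\sum\gamma_j^\sharp$. Take $W$ from Corollary~\ref{supplement}, and let $X'\subset W$ be the proper transform of~$X$. Then (a) holds.

Consider a minor $\Delta=\det(\partial f_a/\partial x_b)_{a,b\leqslant c}$, for some numbering of the affine coordinates. Multiplying the column $(f_a)$ by the adjugate matrix gives equations $g_1,\dots,g_c$ of $X$ with
\begin{equation}
\label{cramer}
\partial g_a/\partial x_a=\Delta,\qquad
\partial g_a/\partial x_b=0\quad(b\leqslant c,\ b\ne a)
\qquad\text{on }X.
\end{equation}
By Cramer's rule their other first derivatives are minors as well, so $g_a\in\fr g$. Since $\fr g^\sharp$ is stable, it contains $\fr e\cdot\partial g_1/\partial x_1$. On the other hand $\fr g^\sharp\O_X\subset\fr e\fr j+\fr e^2\O_X=\fr e\fr j$. Hence $\fr g^\sharp\O_X=\fr e\fr j$, and $\fr j$ becomes invertible on~$X'$.

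Let $w\in D'$. Choose a polynomial $e$ generating $\fr e\O_{W,w}$ and a minor $\Delta$ generating $\fr j\O_{X',w}$. The element $s=e\,\partial g_1/\partial x_1$ generates $\fr g^\sharp$ on $X'$ at~$w$. As $\fr g^\sharp\O_W$ is invertible, $s$ generates it on $W$ at $w$ too. So the functions
$$
y_a=g_a/s,\qquad a=1,\dots,c,
$$
are regular at $w$ and vanish on~$X'$. Let $S\subset W$ be their zero scheme near~$w$.

Restrict $T$ to translations $v\in\A^c$ in the first $c$ coordinates. By (\ref{cramer}), on $X'\times\A^c$ we have
$$
T^*g_a/s\equiv v_a\bmod e/\Delta,
$$
and $e/\Delta$ vanishes at~$w$. Moreover, $T^*s/s$ is a unit equal to~1 for $v=0$. Thus the matrix $\partial(T^*y_a)/\partial v_b$ is the identity at $(w,0)$.

I claim that the map
\begin{equation}
\label{sweep}
S\times\A^c\to W,\qquad(x,v)\mapsto T_v(x),
\end{equation}
is \'etale at $(w,0)$. Let $A$ be the complete local ring of $W$ at~$w$. The automorphism $T^*$ of $A[[v]]$ fixes $v$ and is the identity modulo~$v$. Put $y_a'=(T^*)^{-1}y_a$. The matrix $\partial y_a'/\partial v_b$ is minus the identity at the closed point, so $A\to A[[v]]/(y')$ is an isomorphism. Its composition with the isomorphism $T^*\colon A[[v]]/(y')\to A[[v]]/(y)$ is the map induced by (\ref{sweep}). This proves the claim.

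In particular, $S$ is normal of dimension $N-c$ at $w$, so it coincides there with~$X'$. The map (\ref{sweep}) pulls $D$ back to $D'\times\A^c$. Pulling back a smooth radicial cover proves (b) at $(w,0)$, and translations of $\A^c$ give it at the other points over~$w$. Off $D'$ there is nothing to prove.
\end{proof}

\begin{corol}
\label{compact}
Every smooth quasiprojective variety admits an open embedding $j$ in a normal projective variety $X'$, with complement $D'$, such that $(X'\times\A^c,D'\times\A^c)$ has normal crossings up to Frobenius for some~$c$. For $m$ prime to $p$, the variety $X'$ and all intersections of components of $D'$ satisfy Poincar\'e duality with coefficients in $\Z/m$, and $R^aj_*(\Z/m)$ is the sum of the sheaves $\Z/m(-a)$ on the $a$-fold intersections.
\end{corol}

\begin{proof}
Apply Theorem~\ref{general} to any projective closure. Each component of $D'$ has a Cartier multiple by a power of $p$, and so has a Kummer class. The cohomological assertions say that the maps defined by fundamental classes and by products of Kummer classes are isomorphisms. This can be checked locally, after a smooth surjective base change and a radicial cover, where it is the usual normal crossing case.
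\end{proof}

\begin{corol}
For every smooth projective variety $X$ of positive dimension and every $n$, the space $\B(X,n)$ has a compactification as in Corollary~\ref{compact} that dominates $\Xn/\Sym_n$, and hence $X^n\!/\Sym_n$. For $X=\P^1$ one can take $c=0$.
\end{corol}

\begin{proof}
Apply Theorem~\ref{general} to $\Xn/\Sym_n$ and the complement of $\B(X,n)$. For $X=\P^1$ the symmetric product is $\P^n$. Since it is smooth, the projective birational map to it from $\Xn/\Sym_n$ is the blowup of an ideal whose zero set is the discriminant. Apply Theorem~\ref{main} to this ideal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. \textbf{6} (1997), 789--801.

\bibitem{AO} D. Abramovich and F. Oort, \emph{Alterations and resolution of singularities}, in: Resolution of singularities, Progr. Math. 181, Birkh\"auser, 2000, 39--108.

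\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BP} F. Bogomolov and T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. \textbf{3} (1996), 299--307.

\bibitem{Bou} N. Bourbaki, \emph{Alg\`ebre commutative}, Chapitres V--VI, Hermann, 1964.

\bibitem{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. \textbf{139} (1994), 183--225.

\bibitem{Hir} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{Hu} Y. Hu, \emph{Introduction to universal equations and characteristic-free resolution}, arXiv:2608.10272.

\bibitem{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364, 2014.

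\bibitem{dJ1} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{dJ2} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem{Kato} K. Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994), 1073--1099.

\bibitem{KS} K. Kato and T. Saito, \emph{Ramification theory for varieties over a perfect field}, Ann. of Math. \textbf{168} (2008), 33--96.

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{KL} F. Kir\'aly and W. L\"utkebohmert, \emph{Group actions of prime order on local normal rings}, Algebra Number Theory \textbf{7} (2013), 63--74.

\bibitem{Knudsen} F. Knudsen, \emph{The projectivity of the moduli space of stable curves II}, Math. Scand. \textbf{52} (1983), 161--199.

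\bibitem{LQ} M. Luxton and Z. Qu, \emph{Some results on tropical compactifications}, Trans. Amer. Math. Soc. \textbf{363} (2011), 4853--4876.

\bibitem{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem{Tem} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013), 65--119.

\bibitem{Tev} J. Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007), 1087--1104.

\bibitem{Tian} C. Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem{Ul} A. Ulyanov, \emph{Polydiagonal compactification of configuration spaces}, J. Algebraic Geom. \textbf{11} (2002), 129--159.

\bibitem{Wl} J. W{\l}odarczyk, \emph{Simple Hironaka resolution in characteristic zero}, J. Amer. Math. Soc. \textbf{18} (2005), 779--822.

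\bibitem{Zhu} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. \textbf{185} (2017), 403--492.

\end{thebibliography}

\end{document}
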